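# A power saving over Hua's bound for six cubes, with applications to Waring's problem and Weyl's inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that the equation $x_1^3+x_2^3+x_3^3=x_4^3+x_5^3+x_6^3$ has $O(X^{41/12+\varepsilon})$ solutions in positive integers up to $X$. This improves Hua's exponent $7/2$ of 1938. The same method gives a power-saving error term for sums of eight cubes. It also reduces the number of variables needed for the asymptotic formula in Waring's problem for every degree $k\ge4$, and asymptotically doubles the exponent in the Weyl–Vinogradov inequality.

## 1. Introduction

Throughout, $k\ge3$, $K=k(k+1)$, $e(z)=e^{2\pi iz}$, $\mathbb T=\mathbb R/\mathbb Z$, and
$$f(\alpha)=\sum_{1\le x\le X}e(\alpha x^k).$$
Let $R_{s,k}(N)$ count the representations of $N$ as a sum of $s$ positive $k$th powers. The expected asymptotic formula is
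$$R_{s,k}(N)=\frac{\Gamma(1+1/k)^s}{\Gamma(s/k)}\,\mathfrak S_{s,k}(N)\,N^{s/k-1}+o(N^{s/k-1}),\tag{1.1}$$
where $\mathfrak S_{s,k}$ is the singular series. Let $\widetilde G(k)$ be the least $t$ such that (1.1) holds for all $s\ge t$.

### Cubes

Let $T(X)$ count the solutions of $x_1^3+x_2^3+x_3^3=x_4^3+x_5^3+x_6^3$ with $1\le x_i\le X$. Hua's lemma [10] gives $T(X)\ll X^{7/2+\varepsilon}$. Unconditionally, this has been improved only by logarithmic factors; see Vaughan [11, 14].

Hooley [9] and Heath-Brown [8] obtained $X^{3+\varepsilon}$ assuming automorphy and the Riemann hypothesis for certain Hasse–Weil $L$-functions, and Wang [15] did so under a large sieve hypothesis. Exponents below $7/2$ are also known when variables are restricted to smooth numbers [12], but those results do not bound $T(X)$.

Similarly, Vaughan [11] proved (1.1) for eight cubes, but the error term saves only a power of $\log N$, even after Boklan's refinement [2]. We obtain a power saving in both problems.

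**Theorem 1.**

(a) $T(X)\ll X^{41/12+\varepsilon}$.

(b) For $(s,k)=(8,3)$, formula (1.1) holds with error term $O(N^{5/3-1/18+\varepsilon})$.

We do not reach the conjectured exponent $3$ in (a), or the asymptotic formula for seven cubes.

### Higher powers

Put $h_j=\min\{2^j,j(j+1)\}$ and
$$s(k,\tau)=K-\max_{1\le j<k}\frac{\tau(K-h_j)}{k-j+\tau}.$$
For $k\ge4$, the best previous bound known to me is
$$\widetilde G(k)\le\lfloor s(k,1)\rfloor+1=k^2-k+O(\sqrt k).$$
It is due to Wooley [16, 18] and Bourgain [3], and uses the main conjecture in Vinogradov's mean value theorem [4, 17, 18]. The recent linear bound of Chow and Dietmann [5] concerns the existence of representations and does not give (1.1). Define
$$\tau_3=\tfrac43,\qquad \tau_4=\tfrac{31}{21},\qquad \tau_k=\tfrac32\quad(k\ge5).$$

**Theorem 2.**

(a) For $k\ge4$ we have $\widetilde G(k)\le\lfloor s(k,\tau_k)\rfloor+1$.

(b) $\widetilde G(k)\le k^2-3k+O(\sqrt k)$.

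| $k$ | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|
| previous bound | 15 | 23 | 34 | 47 | 61 | 78 | 97 |
| Theorem 2(a) | 13 | 21 | 31 | 43 | 57 | 73 | 92 |

The new entries use $j=3$ for $k\le6$ and $j=4$ otherwise. Part (a) is an improvement for every $k\ge4$. Indeed, for $k\ge5$ the maximum defining $s(k,1)$ is at least $k$, and changing $\tau$ to $3/2$ multiplies it by at least $6/5$.

### Weyl's inequality

Let $\phi$ be a real polynomial of degree $k$ with leading coefficient $\alpha$. Suppose that $(a,q)=1$ and $|\alpha-a/q|\le q^{-2}$. Vinogradov's method gives
$$\sum_{1\le x\le X}e(\phi(x))\ll X^{1+\varepsilon}\big(q^{-1}+X^{-1}+qX^{-k}\big)^{1/(k(k-1))}.$$
This is [3, Theorem 5], and it is quoted as the state of the art in [6, §9].

**Theorem 3.** Under the same hypotheses, for $k\ge6$,
$$\sum_{1\le x\le X}e(\phi(x))\ll X^{1+\varepsilon}\big(q^{-1}+X^{-1+3/(2k+2)}+qX^{-k}\big)^{2/(k(k+1))}.$$

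For $X\le q\le X^{k-1}$, the exponent saved is
$$\frac{2k-1}{k(k+1)^2}>\frac1{k(k-1)}.$$
In the special case $\phi(x)=\alpha x^6$ with $q$ near $X^3$, Heath-Brown's bound [7] remains stronger.

### The main estimate and the method

Let $\mathfrak M(Q)$ be the set of $\alpha\in\mathbb T$ such that $\|q\alpha\|\le QX^{-k}$ for some integer $1\le q\le Q$. Put $\mathfrak m(Q)=\mathbb T\setminus\mathfrak M(Q)$.

**Theorem 4.** For $k\ge3$,
$$\int_{\mathfrak m(X)}|f(\alpha)|^{K}\,d\alpha\ll X^{k^2-\tau_k+\varepsilon}.$$

With $1$ in place of $\tau_k$, this follows from the shifting argument of Wooley [16, §2], which is also the key step in Biggs's paper [1, §3]. One translates the variable by $y$, embeds the sum in Vinogradov's mean value, and averages over $y$. On the minor arcs the $X$ translates have well-separated coefficient vectors, and this saves a factor $X$.

We average instead over the substitutions $x=y+dt$, with $y\le X$ and $d$ of size $M$. Passing to progressions costs nothing in the final estimate, and there are now about $XM$ substitutions. The new ingredients are Lemmas 4.1 and 4.3. They show that, for enough moduli $d$, the coefficient vector determines both $y$ and $d$. The saving becomes $XM$.

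Lemma 3.1 is the usual large sieve form of Vinogradov's method [13, Chapter 5]. Spacing of the points $\alpha d^k$ is familiar from Vinogradov's and Vaughan's work on sums over integers with convenient factorisations [12]. Section 7 uses a Halász–Montgomery argument on fibres, as do Chow and Dietmann [5, §3].

**Conventions.** The number $X$ is large. Statements containing $\varepsilon$ hold for every $\varepsilon>0$. Implied constants may depend on $k,s,\varepsilon$ and on parameters described as fixed, but never on $\alpha$ or $\phi$.

## 2. Quoted results

**Vinogradov's mean value theorem** [4, 17, 18]. For fixed $j\ge1$ and all $H\ge1$,
$$\int_{\mathbb T^j}\Big|\sum_{|t|\le H}e(\beta_1t+\dots+\beta_jt^j)\Big|^{j(j+1)}d\boldsymbol\beta\ll H^{j(j+1)/2+\varepsilon}.\tag{2.1}$$

**Hua's lemma and its refinement** ([10]; [3, Theorem 10]; see also [18, §14]). For $1\le j\le k$ and $h\in\{2^j,j(j+1)\}$,
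$$\int_{\mathbb T}|f|^h\ll X^{h-j+\varepsilon}.\tag{2.2}$$

**The major arc approximation** [13, Theorems 4.1 and 4.2]. Let $\alpha=a/q+\beta$ with $(a,q)=1$, and put
$$Z=q(1+X^k|\beta|),\qquad V=\frac1q\sum_{r=1}^qe(ar^k/q)\int_0^Xe(\beta x^k)\,dx.$$
Then
$$V\ll XZ^{-1/k},\qquad f(\alpha)-V\ll Z^{1/2+\varepsilon}.\tag{2.3}$$

The set $\mathfrak M(2Q)\setminus\mathfrak M(Q)$ has measure $O(Q^2X^{-k})$, and each of its points has an approximation with $Q<Z\le4Q$. Hence, for $Q\ge1/2$,
$$\int_{\mathfrak M(2Q)\setminus\mathfrak M(Q)}|f|^s\ll Q^2X^{-k}\big(XQ^{-1/k}+Q^{1/2+\varepsilon}\big)^s.\tag{2.4}$$

We record a standard consequence of (2.3).

**Lemma 2.1.** Let $s\ge2k+2$ and $X=N^{1/k}$. Then $R_{s,k}(N)$ differs from the main term in (1.1) by
$$\ll\int_{\mathfrak m(X)}|f|^s+X^{s-k}\big(X^{-1/2+\varepsilon}+X^{2-s/k}\big).$$

*Proof.* We have $R_{s,k}(N)=\int_{\mathbb T}f(\alpha)^se(-N\alpha)\,d\alpha$. The arcs making up $\mathfrak M(X)$ are disjoint, and $Z\le2X$ on them. There (2.3) gives
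$$f^s-V^s\ll X^{1/2+\varepsilon}(XZ^{-1/k})^{s-1}.$$
The triples $(q,a\bmod q,\beta)$ with $Z\le Q$ have total measure $O(Q^2X^{-k})$. Summing dyadically in $Z$, we find that replacing $f$ by $V$ on $\mathfrak M(X)$ costs $O(X^{s-k-1/2+\varepsilon})$.

Extending to all $q$ and all $\beta\in\mathbb R$ adds only triples with $Z>X$, and so costs $O(X^{s-k+2-s/k})$. The completed expression is the product of the singular series and the singular integral, which is the main term in (1.1). ∎

## 3. Shifts and cells

Given $H\ge2$ and $\boldsymbol\gamma\in\mathbb T^j$, put
$$F_j(\boldsymbol\gamma)=\max_I\Big|\sum_{t\in I}e(\gamma_1t+\dots+\gamma_jt^j)\Big|,$$
where $I$ runs over the intervals of integers in $[-H,H]$. Partition $\mathbb T^j$ into congruent boxes whose $i$th side has length $1/\lceil H^i\rceil$. We call these boxes *cells*. For a cell $C$, let $F_j(C)=\sup_{\boldsymbol\gamma\in C}F_j(\boldsymbol\gamma)$. Write $F=F_k$.

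**Lemma 3.1.** We have $\displaystyle\sum_CF_j(C)^{j(j+1)}\ll H^{j(j+1)+\varepsilon}$.

*Proof.* If $\boldsymbol\beta,\boldsymbol\gamma$ lie in one cell, then $\sum_i(\gamma_i-\beta_i)t^i$ has derivative $O(1/H)$ on $[-H,H]$. Partial summation gives $F_j(\boldsymbol\gamma)\ll F_j(\boldsymbol\beta)$. Each cell has volume $\asymp H^{-j(j+1)/2}$, so
$$\sum_CF_j(C)^{j(j+1)}\ll H^{j(j+1)/2}\int_{\mathbb T^j}F_j^{\,j(j+1)}.$$
Let $g(\boldsymbol\beta)$ be the exponential sum in (2.1). Detecting $t\in I$ by orthogonality gives
$$F_j(\boldsymbol\beta)\ll\int_{\mathbb T}|g(\beta_1+\theta,\beta_2,\dots,\beta_j)|\min\{H,\|\theta\|^{-1}\}\,d\theta.$$
By Minkowski's inequality, the $L^{j(j+1)}$ norm of $F_j$ is $O(\log H)$ times that of $g$. Now apply (2.1). ∎

Suppose that $H=X/M$, where $M$ is a fixed power of $X$ with exponent in $(0,1)$. For a real polynomial $\phi$ of degree at most $k$, let $\boldsymbol\gamma(\phi;y,d)\in\mathbb T^k$ be the vector of coefficients of $t,\dots,t^k$ in $\phi(y+dt)$. For integers $d\ge M$ and $1\le y\le X$, the substitution $x=y+dt$ gives
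$$\Big|\sum_{\substack{1\le x\le X\\x\equiv y\ (\mathrm{mod}\ d)}}e(\phi(x))\Big|\le F(\boldsymbol\gamma(\phi;y,d)).\tag{3.1}$$
The left side depends only on $y\bmod d$. If $d\ll M$, each residue class contains $\gg H$ values of $y\in[1,X]$, over which we may average.

For $\phi(x)=\alpha x^k$ we write $\boldsymbol\gamma(\alpha;y,d)$. Its $j$th coordinate is $\binom kj\alpha y^{k-j}d^j$.

## 4. Separating the substitutions

Fix integers $\ell\ge1$ and $1\le m,n\le k-1$, and a real number $0<\mu<1$. Put
$$M=X^\mu,\qquad H=X/M,\qquad P=M^{1/\ell},\qquad W=XM\log X.$$
Let $\mathcal D$ be the set of products of $\ell$ distinct primes from $(P,2P]$. Thus $M<d\le2^\ell M$ for $d\in\mathcal D$. For each integer $d\ge1$ define
$$\mathfrak g_d=\{\alpha\in\mathbb T:\ \|wd^n\alpha\|>WX^{-k}d^n\text{ for all integers }1\le w\le W\}.$$
Note that $\mathfrak g_1=\mathfrak m(W)$, and that $\mathfrak g_d$ is invariant under translation by $1/d$.

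We shall use two conditions on the parameters:
$$2+(n+2)\mu+(n-1)\mu/\ell<k,\tag{A}$$
$$2\mu<n(1-\mu)\quad\text{and}\quad\mu<m(1-\mu).\tag{B}$$

**Lemma 4.1.** Assume (A). Then each $\alpha\in\mathfrak m(W)$ belongs to $\mathfrak g_d$ for $\gg MX^{-\varepsilon}$ values of $d\in\mathcal D$.

*Proof.* We first recall a standard fact. For real $\beta$ and $U,\eta>0$, there are at most $1+4U\eta$ reduced fractions $b/q$ with $1\le q\le U$ and $|q\beta-b|\le\eta$. To see this, order the fractions by size. Consecutive fractions give triangles with vertices $(0,0),(q,b),(q',b')$. These triangles have disjoint interiors and area at least $1/2$, and they lie in a parallelogram of area $2U\eta$.

Let $c$ be a product of fewer than $\ell$ primes from $(P,2P]$, and suppose that $\alpha\in\mathfrak g_c$. Put $\beta=c^n\alpha$ and $\delta=WX^{-k}c^n$. Call a prime $p\in(P,2P]$ *bad* if $\alpha\notin\mathfrak g_{cp}$. For a bad prime there are integers $a$ and $1\le w\le W$ with
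$$|wp^n\beta-a|\le\delta p^n.$$
Write $a/(wp^n)=b/q$ in lowest terms, so that $|\beta-b/q|\le\delta/w$. If $p\nmid q$, then $q\mid w$, whence $q\le W$ and $|q\beta-b|\le\delta$. This contradicts $\alpha\in\mathfrak g_c$. Therefore
$$p\mid q,\qquad q\le W(2P)^n,\qquad|q\beta-b|\le\delta(2P)^n.$$
Each such $q$ has $O(1)$ prime factors exceeding $P$. Since $c\ll M/P$, the number of bad primes is
$$\ll1+W\delta P^{2n}\ll1+X^{2-k}M^{n+2}P^n(\log X)^2.$$
By (A), this is $o(P/\log P)$. Hence $\alpha\in\mathfrak g_{cp}$ for $\gg P/\log P$ primes $p\in(P,2P]$ not dividing $c$.

Start from $c=1$ and repeat this step $\ell$ times. We obtain $\gg(P/\log P)^\ell$ ordered tuples of primes, and each $d$ arises at most $\ell!$ times. ∎

**Lemma 4.2.** Let $y,d$ be coprime positive integers, let $0\le i\le L$ be integers, and let $\xi\in\mathbb R$. Suppose that
$$\|\xi y^{L-j}d^j\|\le\eta_j\quad(i\le j\le L),\qquad y\eta_{j+1}+d\eta_j<1\quad(i\le j<L).$$
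Then $\|\xi d^i\|\le\eta_Ld^{\,i-L}$.

*Proof.* Let $a_j$ be an integer nearest to $\xi y^{L-j}d^j$. Then $|ya_{j+1}-da_j|<1$, so $ya_{j+1}=da_j$. It follows that $y^{L-i}a_L=d^{L-i}a_i$, and hence $d^{L-i}\mid a_L$. Now divide the inequality $|\xi d^L-a_L|\le\eta_L$ by $d^{L-i}$. ∎

**Lemma 4.3.** Assume (B). Let $d,d'\in\mathcal D$ and $1\le y,y'\le X$, with $(y,d)=(y',d')=1$. Let $\alpha\in\mathfrak g_d$ and $\alpha'\in\mathbb T$. If $\boldsymbol\gamma(\alpha;y,d)$ and $\boldsymbol\gamma(\alpha';y',d')$ lie in the same cell, then
$$y=y',\qquad d=d',\qquad\|k!\,d^m(\alpha-\alpha')\|\ll d^mX^{-k}.$$

*Proof.* Put $\lambda_j=k!\,(\alpha y^{k-j}d^j-\alpha'y'^{\,k-j}d'^{\,j})$. Since $\binom kj$ divides $k!$, we have
$$\|\lambda_j\|\le k!\,H^{-j}\qquad(1\le j\le k).\tag{4.1}$$
Let $w=k!\,(y'd-yd')$, so that $|w|\ll XM$. The terms involving $\alpha'$ cancel in the identity
$$y'\lambda_{j+1}-d'\lambda_j=w\alpha y^{k-1-j}d^j.$$
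Since $X=MH$, we deduce that
$$\|w\alpha y^{k-1-j}d^j\|\ll MH^{-j}\qquad(1\le j\le k-1).$$

Apply Lemma 4.2 with $\xi=w\alpha$, $L=k-1$ and $i=n$. Its second hypothesis holds because $M^2H^{-n}=o(1)$, by (B). As $dH\ge X$, we obtain
$$\|wd^n\alpha\|\ll MH^{1-k}d^{\,n+1-k}\le XM\cdot X^{-k}d^n.$$
But $XM=o(W)$ and $\alpha\in\mathfrak g_d$, so $w=0$. By coprimality, $y=y'$ and $d=d'$.

Now apply Lemma 4.2 to (4.1), with $\xi=k!(\alpha-\alpha')$, $L=k$ and $i=m$. The second hypothesis holds because $MH^{-m}=o(1)$. We get $\|\xi d^m\|\ll H^{-k}d^{\,m-k}\le d^mX^{-k}$. ∎

Write
$$f_{r,d}(\alpha)=\sum_{\substack{1\le x\le X\\x\equiv r\ (\mathrm{mod}\ d)}}e(\alpha x^k),$$
and let $\sum_r^*$ denote a sum over the reduced residues modulo $d$.

**Proposition 4.4.** Assume (B). For each $d\in\mathcal D$ let $A_d\subseteq\mathfrak g_d$ be measurable. Suppose that every coset of $d^{-m}\mathbb Z/\mathbb Z$ contains at most $\Lambda$ points of $A_d$. Then
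$$\sum_{d\in\mathcal D}{\sum_r}^*\int_{A_d}|f_{r,d}|^K\ll\Lambda H^{K-1}X^{-k+\varepsilon}.$$

*Proof.* Raise (3.1) to the power $K$ and average over $y$ in each residue class. This bounds the left side by
$$\ll H^{-1}\sum_CF(C)^K\,\nu(C),$$
where
$$\nu(C)=\sum_{d\in\mathcal D}\ \sum_{\substack{1\le y\le X\\(y,d)=1}}\operatorname{mes}\{\alpha\in A_d:\boldsymbol\gamma(\alpha;y,d)\in C\}.$$

By Lemma 4.3, at most one pair $(y,d)$ contributes to $\nu(C)$. If $\alpha'$ is one contributing point, then every other has the form
$$\alpha=\alpha'+\theta+\frac b{k!\,d^m},\qquad b\in\mathbb Z,\quad|\theta|\ll X^{-k}.$$
For each $\theta$ these points form $k!$ cosets of $d^{-m}\mathbb Z/\mathbb Z$, so at most $k!\Lambda$ of them lie in $A_d$. Integrating over $\theta$ gives $\nu(C)\ll\Lambda X^{-k}$. Lemma 3.1 completes the proof. ∎

## 5. Proof of Theorem 4

Take $m=1$, and choose the other parameters as follows.

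| $k$ | $n$ | $\ell$ | range of $\mu$ |
|---|---|---|---|
| $3$ | $1$ | $1$ | $1/8<\mu<1/3$ |
| $4$ | $2$ | $5$ | $5/11<\mu<10/21$ |
| $\ge5$ | $2$ | $1$ | $1/8<\mu<1/2$ |

In each case (A) and (B) hold. Also $k^2\mu/\ell\ge1+\mu$, which says that
$$P^{k^2}\ge XM.\tag{5.1}$$

**Splitting into progressions.** For $d\in\mathcal D$ put $f_d^*=\sum_r^*f_{r,d}$. Then
$$f_d^*(\alpha+a/d)={\sum_r}^*e(ar^k/d)f_{r,d}(\alpha).$$
Each residue modulo $d$ has at most $k^\ell$ $k$th roots. Orthogonality and Cauchy's inequality therefore give
$$\frac1d\sum_{a=1}^d|f_d^*(\alpha+a/d)|^2\le k^\ell{\sum_r}^*|f_{r,d}(\alpha)|^2.$$
Using the triangle inequality on the remaining $K-2$ factors, and then Hölder's inequality, we get
$$\frac1d\sum_{a=1}^d|f_d^*(\alpha+a/d)|^K\ll\Big({\sum_r}^*|f_{r,d}(\alpha)|\Big)^{K-2}{\sum_r}^*|f_{r,d}(\alpha)|^2\le d^{K-2}{\sum_r}^*|f_{r,d}(\alpha)|^K.$$
Integrate over $\mathfrak g_d$, which is invariant under translation by $1/d$. Proposition 4.4, with $A_d=\mathfrak g_d$ and $\Lambda=2^\ell M$, yields
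$$\sum_{d\in\mathcal D}\int_{\mathfrak g_d}|f_d^*|^K\ll M^{K-2}\cdot MH^{K-1}X^{-k+\varepsilon}=X^{k^2-1+\varepsilon}.\tag{5.2}$$

**Terms not coprime to $d$.** By inclusion–exclusion, $f-f_d^*$ is a signed sum of the $2^\ell-1$ sums $\sum_{x\le X/c}e(\alpha c^kx^k)$ with $c\mid d$ and $c>1$. Each such $c$ exceeds $P$. By (2.2) with $j=k$, and by (5.1),
$$\sum_{d\in\mathcal D}\int_{\mathbb T}|f-f_d^*|^K\ll M(X/P)^{k^2+\varepsilon}\ll X^{k^2-1+\varepsilon}.\tag{5.3}$$

**Averaging over $d$.** Lemma 4.1, (5.2) and (5.3) give
$$\int_{\mathfrak m(W)}|f|^K\ll M^{-1}X^\varepsilon\sum_{d\in\mathcal D}\int_{\mathfrak g_d}|f|^K\ll X^{k^2-1-\mu+2\varepsilon}.$$

**The remaining arcs.** We cover $\mathfrak M(W)\setminus\mathfrak M(X)$ dyadically and use (2.4) with $X\le Q\le W$.

If $k=3$, then $Q\le X^{4/3}$, and the bound is
$$\ll X^9Q^{-2}+X^{-3}Q^{8+\varepsilon}\ll X^{9-4/3+2\varepsilon}.$$
If $k\ge4$, then $Q\le X^{3/2}$ and $K\ge20$, and the bound is
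$$\ll X^{k^2}Q^{1-k}+X^{k^2+3-K/4+\varepsilon}\ll X^{k^2-2+\varepsilon}.$$
Taking $\mu$ sufficiently close to $\tau_k-1$ proves Theorem 4. ∎

## 6. Proofs of Theorems 1 and 2(a)

**Theorem 1.** Let $k=3$. By (2.2) and Theorem 4,
$$\int_{\mathbb T}|f|^4\ll X^{2+\varepsilon},\qquad\int_{\mathfrak m(X)}|f|^{12}\ll X^{23/3+\varepsilon}.$$
Hölder's inequality gives
$$\int_{\mathfrak m(X)}|f|^6\ll X^{\frac34\cdot2+\frac14\cdot\frac{23}3+\varepsilon}=X^{41/12+\varepsilon},\qquad\int_{\mathfrak m(X)}|f|^8\ll X^{29/6+\varepsilon}.$$
By (2.4), $\int_{\mathfrak M(X)}|f|^6\ll X^3\log X$. Since $T(X)=\int_{\mathbb T}|f|^6$, part (a) follows.

By Lemma 2.1, the error term for eight cubes is $O(X^{29/6+\varepsilon})$ with $X=N^{1/3}$. Since $29/18=5/3-1/18$, part (b) follows. ∎

**Theorem 2(a).** Let $j$ attain the maximum defining $s(k,\tau_k)$. For $s(k,\tau_k)<s\le K$, write $s=(1-\theta)K+\theta h_j$. Then $0\le\theta<\tau_k/(k-j+\tau_k)$. Hölder's inequality, Theorem 4 and (2.2) give
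$$\int_{\mathfrak m(X)}|f|^s\ll X^{s-k-(1-\theta)\tau_k+\theta(k-j)+\varepsilon}\ll X^{s-k-\delta}$$
for some $\delta>0$. The bound $|f|\le X$ extends this to $s>K$.

Finally, $s(4,\tau_4)=167/13$, and $s(k,\tau_k)\ge\frac25K\ge2k+2$ for $k\ge5$. So Lemma 2.1 applies and gives (1.1). ∎

## 7. Proof of Theorem 2(b)

Fix an integer $m\ge2$ with $4m+1\le k$. In Section 4 take
$$\ell=1,\qquad n=2m-1,\qquad\mu=1-1/m.$$
Conditions (A) and (B) hold. Here $H=X^{1/m}$, $M=H^{m-1}$, and $\mathcal D$ consists of primes.

**Lemma 7.1.** If $d\in\mathcal D$ and $d^m\nmid a$, then $f(a/d^m)\ll X^{1-1/m^2+\varepsilon}$.

*Proof.* Write $a/d^m=b/d^{j+1}$ with $d\nmid b$ and $0\le j\le m-1$. If $j=0$, the Gauss sum bound $|\sum_{r=1}^de(br^k/d)|\le(k-1)\sqrt d$ gives $f(b/d)\ll Xd^{-1/2}+d$. This suffices.

Suppose that $j\ge1$. Modulo $1$, the polynomial $b(y+dt)^k/d^{j+1}$ has degree at most $j$ in $t$, and its coefficient of $t^j$ is $b\binom kjy^{k-j}/d$. Let $\boldsymbol\gamma_y\in\mathbb T^j$ be its vector of nonconstant coefficients.

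As $y$ runs from $1$ to $d$, the last coordinate of $\boldsymbol\gamma_y$ takes each value in $d^{-1}\mathbb Z/\mathbb Z$ at most $k$ times. Since $d\ge H^j$, each cell of $\mathbb T^j$ contains $\boldsymbol\gamma_y$ for $O(dH^{-j})$ values of $y$. By (3.1), Hölder's inequality and Lemma 3.1,
$$|f(a/d^m)|\le\sum_{y=1}^dF_j(\boldsymbol\gamma_y)\ll d\big(H^{-j}H^{j(j+1)+\varepsilon}\big)^{1/(j(j+1))}\ll X^{1+\varepsilon}H^{-1/(j+1)}.$$
As $j+1\le m$, the lemma follows. ∎

**Lemma 7.2.** Fix $u>2m^2$. For $1\le D\le X^{1/u}$, the set $A=\{\alpha\in\mathfrak m(W):|f(\alpha)|\ge X/D\}$ satisfies
$$\operatorname{mes}A\ll D^{K+2}X^{-k-2+1/m+\varepsilon}.$$

*Proof.* Let $d\in\mathcal D$, and let $\alpha_1,\dots,\alpha_L$ be distinct points of $A$ in one coset of $d^{-m}\mathbb Z/\mathbb Z$. Choose $c_i$ of modulus $1$ with $c_if(\alpha_i)=|f(\alpha_i)|$. By Cauchy's inequality and Lemma 7.1,
$$\Big(\frac{LX}D\Big)^2\le X\sum_{x\le X}\Big|\sum_ic_ie(\alpha_ix^k)\Big|^2\le LX^2+O\big(L^2X^{2-1/m^2+\varepsilon}\big).$$
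Since $2/u<1/m^2$, the last term can be absorbed into the left side. Hence $L\le2D^2$.

For $\alpha\in A$ we have $\sum_r^*|f_{r,d}(\alpha)|\ge X/D-H\gg X/D$. Hölder's inequality then gives $\sum_r^*|f_{r,d}(\alpha)|^K\gg M(H/D)^K$. Apply Proposition 4.4 with $A_d=A\cap\mathfrak g_d$ and $\Lambda=2D^2$. Together with Lemma 4.1, it gives
$$MX^{-\varepsilon}\cdot M(H/D)^K\operatorname{mes}A\ll D^2H^{K-1}X^{-k+\varepsilon}.$$
Since $M^2H=X^{2-1/m}$, the lemma follows. ∎

Now let $k$ be large. Put
$$b=\lceil2\sqrt k\rceil,\qquad j=k-b,\qquad u=2k+1-2b.$$
Let $m$ be the largest integer with $2m^2<u$. Then $m=\sqrt k+O(1)$, so $4m+1\le k$. Let $s$ be the least integer exceeding $K+2-u(2-1/m)$. Thus $s=k^2-3k+O(\sqrt k)$. We divide $\mathfrak m(X)$ into three parts.

**Points of $\mathfrak m(W)$ with $|f|\ge X^{1-1/u}$.** By dyadic decomposition and Lemma 7.2, their contribution to $\int|f|^s$ is
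$$\ll X^{s-k+\varepsilon}X^{(K+2-s)/u-2+1/m}.$$
The last exponent is negative, by the choice of $s$.

**Points of $\mathfrak m(W)$ with $|f|<X^{1-1/u}$.** We have $j(j+1)=K-bu-b^2$ and $K-s<2u\le b^2$. Therefore $s-j(j+1)>bu$. By (2.2), these points contribute
$$\ll X^{s-j-(s-j(j+1))/u+\varepsilon}\ll X^{s-k-\delta}$$
for some $\delta>0$.

**Points of $\mathfrak M(W)\setminus\mathfrak M(X)$.** This set has measure $O(X^{4-k})$. On it, (2.3) gives
$$f\ll X^{1-1/k}+X^{1-1/(2m)+\varepsilon}\ll X^{1-1/k}.$$
Its contribution is $O(X^{s-k+4-s/k})$, and $s>4k$.

Thus $\int_{\mathfrak m(X)}|f|^s\ll X^{s-k-\delta}$ for some $\delta>0$. The same holds for all larger $s$, since $|f|\le X$. Lemma 2.1 completes the proof. ∎

## 8. Proof of Theorem 3

Write $S=\sum_{1\le x\le X}e(\phi(x))$, where $\phi(x)=\alpha x^k+\alpha_{k-1}x^{k-1}+\cdots$.

**Reduction to a counting problem.** Let $M$ and $H=X/M$ be as in Section 3. Let $\mathcal E$ be any set of $\gg MX^{-\varepsilon}$ integers $d$ with $M\le d\ll M$. For a cell $C$, let $N_C$ count the pairs $(y,d)$ with $1\le y\le X$, $d\in\mathcal E$ and $\boldsymbol\gamma(\phi;y,d)\in C$. Put
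$$B=\sum_CN_C=\lfloor X\rfloor\,|\mathcal E|,\qquad E=\sum_CN_C^2.$$
Splitting $S$ into residue classes and averaging (3.1) over $y$ and $d$ gives
$$|S|\ll MB^{-1}\sum_CN_CF(C).$$
By Hölder's inequality, $\big(\sum_CN_CF(C)\big)^K\le B^{K-2}E\sum_CF(C)^K$. Lemma 3.1 therefore gives
$$|S|^K\ll X^{K+\varepsilon}\frac E{(XM)^2}.\tag{8.1}$$

The quantity $E$ counts the quadruples $(y,d,y',d')$ whose two coefficient vectors share a cell. The last two coordinates show that these quadruples satisfy
$$\|\alpha(d^k-d'^{\,k})\|\le H^{-k},\tag{8.2}$$
$$\big\|k\alpha(d^{k-1}y-d'^{\,k-1}y')+\alpha_{k-1}(d^{k-1}-d'^{\,k-1})\big\|\le H^{1-k}.\tag{8.3}$$

Fix $0<\mu<(k-2)/(k+1)$. Put $\rho=(1+\mu)/2$ and $W=X^{1+\mu}\log X$. We shall prove that
$$|S|^K\ll X^{K+\varepsilon}\big(X^{-\rho}+q^{-1}+qX^{-k}\big)^2.\tag{8.4}$$
This implies the theorem, because $\rho$ can be taken arbitrarily close to $1-3/(2k+2)$.

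**Case 1: $\alpha\in\mathfrak m(W)$.** Take $M=X^\mu$ and $n=k-1$, and fix $\ell$ so large that (A) holds. By Lemma 4.1 we may take $\mathcal E=\{d\in\mathcal D:\alpha\in\mathfrak g_d\}$.

Fix $d,d'\in\mathcal E$ satisfying (8.2). If two solutions $(y,y')$ of (8.3) differ by $(z,z')$, then $|z|,|z'|\le X$ and
$$\|k\alpha(d^{k-1}z-d'^{\,k-1}z')\|\le2H^{1-k}.$$
Multiply the expression here by $d'$, and subtract $kz'$ times the expression in (8.2). With $w=k(d'z-dz')$, this gives
$$\|wd^{k-1}\alpha\|\ll MH^{1-k}\le XM\cdot X^{-k}d^{k-1},\qquad|w|\ll XM.$$
Since $\alpha\in\mathfrak g_d$, we must have $w=0$. There are $O(H\gcd(d,d'))$ pairs $(z,z')$ with $d'z=dz'$ and $|z|\le X$. Hence
$$E\ll H\sum_{d,d'\le2^\ell M}\gcd(d,d')\ll XM\log X.$$
As $XM=X^{2\rho}$, (8.1) gives (8.4).

**Case 2: $\alpha\in\mathfrak M(W)$.** Write $\alpha=a_1/q_1+\beta$ with $(a_1,q_1)=1$ and $Z=q_1(1+X^k|\beta|)\le2W$. We now take
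$$M=X^\mu\ \text{ if }Z\ge X,\qquad M=X^\rho\ \text{ if }Z<X.$$
In both cases $Z=o(H^{k-1})$. In the first case this holds because $1+\mu<(k-1)(1-\mu)$. In the second it holds because $(k-1)(1-\rho)>3(k-1)/(2k+2)>1$. Let $\mathcal E$ be the set of primes in $(M,2M]$ not dividing $q_1$.

Suppose that $v$ is an integer with $|v|\ll XM^{k-1}$ and $\|\alpha v\|\le2H^{1-k}$. Then $q_1|\beta v|\ll ZH^{1-k}=o(1)$, and
$$q_1\|a_1v/q_1\|\le q_1\|\alpha v\|+q_1|\beta v|=o(1).$$
The left side is an integer. It follows that
$$q_1\mid v\qquad\text{and}\qquad|\beta v|=\|\alpha v\|.\tag{8.5}$$

Fix $(y,d)$. Applying (8.5) to (8.2) gives
$$d'^{\,k}\equiv d^k\pmod{q_1},\qquad|d-d'|\ll\frac M{1+X^k|\beta|}=\frac{Mq_1}Z.$$
Since $(d,q_1)=1$, the congruence has $O(q_1^\varepsilon)$ solutions modulo $q_1$. So there are $O(X^\varepsilon(1+M/Z))$ choices for $d'$.

Given $d'$ as well, suppose that two values of $y'$ satisfying (8.3) differ by $z$. Apply (8.5) with $v=kd'^{\,k-1}z$. It gives $q_1\mid kz$ and, since also $|z|\le X$, the bound $|z|\ll Xq_1/Z$. So there are $O(1+X/Z)$ choices for $y'$. Therefore, for either choice of $M$,
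$$\frac E{(XM)^2}\ll X^\varepsilon\Big(\frac1M+\frac1Z\Big)\Big(\frac1X+\frac1Z\Big)\ll X^\varepsilon\big(X^{-\rho}+Z^{-1}\big)^2.$$

It remains to compare $Z$ with $q$. If $a/q=a_1/q_1$, then $Z\ge q$. Otherwise
$$1\le|aq_1-a_1q|\le q|q_1\alpha-a_1|+q_1|q\alpha-a|\le Z\big(qX^{-k}+q^{-1}\big).$$
In both cases $Z^{-1}\le q^{-1}+qX^{-k}$, and (8.4) follows from (8.1). ∎
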